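\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Triangle removal and greedy matchings]{Random triangle removal and greedy matchings\\ in arbitrary regular hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $k\ge3$ and let $H$ be any $D$-regular $k$-uniform hypergraph on $N$ vertices with bounded codegrees. We prove that, as $D\to\infty$, the random greedy matching leaves $(1+o(1))N((k-1)D)^{-1/(k-1)}$ vertices uncovered, with high probability and in expectation. This confirms a conjecture of Alon, Kim and Spencer (1997), with the sharp constant. In particular, random triangle removal started from any graph with $N$ edges, each lying in $D$ triangles, ends with $(1+o(1))N/\sqrt{2D}$ edges.

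For the complete graph the exponent is due to Bohman, Frieze and Lubetzky, and the constant was recently found by OpenAI and by Keevash. Keevash also treated hypergraphs of polynomial size that have few short cycles and satisfy a stability condition. We need none of these hypotheses. The main tool is a potential function for the degree fluctuations whose drift can be bounded one edge at a time.
\end{abstract}
\maketitle

\section{Introduction}

Given a graph, pick one of its triangles uniformly at random, delete its three edges, and go on for as long as there is a triangle to pick. How many edges are left? This is a special case of a question about the \emph{random greedy matching} in a $k$-uniform hypergraph $H$, which is built by repeatedly selecting a uniformly random edge disjoint from those already selected. Let $U(H)$ be the number of vertices that remain uncovered. Triangle removal is the case where the vertices of $H$ are the edges of a graph and the edges of $H$ are its triangles. That hypergraph is \emph{linear}: the codegree of two vertices, meaning the number of edges containing both, is at most $1$.

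Bollob\'as and Erd\H{o}s conjectured in 1990 that triangle removal from $K_n$ leaves order $n^{3/2}$ edges. After upper bounds by Spencer~\cite{Spencer}, R\"odl and Thoma~\cite{RT} and Grable~\cite{Grable}, Bohman, Frieze and Lubetzky~\cite{BFL} proved that the answer is $n^{3/2+o(1)}$ with high probability (w.h.p.). Joos and K\"uhn~\cite{JK} found the exponent for the removal of any strictly balanced hypergraph from a pseudorandom host. In 2026, OpenAI~\cite{OpenAI} and Keevash~\cite{Keevash} obtained the asymptotic value $n^{3/2}/(2\sqrt2)$ for $K_n$, and Keevash also determined the constant for the removal of any strictly balanced hypergraph.

Alon, Kim and Spencer~\cite{AKS} expected regularity alone to be enough. Using a semi-random construction they showed that every linear $D$-regular $H$ on $N$ vertices has a matching missing at most $ND^{-1/(k-1)+o(1)}$ vertices, and they conjectured that the random greedy matching does as well. In this generality, Bennett and Bohman~\cite{BB}, improving on Wormald~\cite{Wormald}, reached half of the conjectured exponent: if the codegrees are at most $\Delta$ and $D/\Delta=(\log N)^{\omega(1)}$, then w.h.p.\ $U(H)\le N(\Delta/D)^{1/(2k-2)+o(1)}$. Keevash~\cite{Keevash} found the asymptotics of $U(H)$ for nearly regular $H$ under three further hypotheses: $N$ is polynomial in $D$, few edges lie on short cycles, and the linearized equations for the survival probabilities are stable. The last of these fails for every $k$-partite hypergraph.

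Our main result proves the conjecture and determines the constant.

\begin{maintheorem}\label{thm:main}
Fix $k\ge3$ and $\Delta\ge1$. Let $H$ be a $k$-uniform hypergraph on $N$ vertices, without repeated edges, whose codegrees are at most $\Delta$ and whose degrees are all $D+o(\sqrt D)$, where $D\to\infty$. Then
\[
\frac{U(H)}{N\,((k-1)D)^{-1/(k-1)}}\longrightarrow 1\qquad\text{in }L^1.
\]
\end{maintheorem}

\begin{maincorollary}\label{cor:tri}
Start random triangle removal from any graph with $N$ edges, each of which lies in $D+o(\sqrt D)$ triangles, where $D\to\infty$. Then the final number of edges is $(1+o(1))N/\sqrt{2D}$, w.h.p.\ and in expectation.
\end{maincorollary}

No relation between $N$ and $D$ is assumed. For example, the random greedy matching misses $(1+o(1))\sqrt n$ points in every Steiner triple system of order $n$, and the random greedy partial transversal misses $(1+o(1))\sqrt{n/2}$ rows in every Latin square of order $n$. For unrestricted codegrees we double the exponent of~\cite{BB} and remove the $o(1)$.

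\begin{maintheorem}\label{thm:codeg}
For each $k\ge3$ there is $C_k$ such that every $D$-regular $k$-uniform hypergraph $H$ on $N$ vertices with codegrees at most $\Delta$, repeated edges allowed, satisfies $\E U(H)\le C_kN(\Delta/D)^{1/(k-1)}$.
\end{maintheorem}

Theorem~\ref{thm:codeg} is tight up to $C_k$: repeat each edge of a regular linear hypergraph $\Delta$ times and apply Theorem~\ref{thm:main}. Theorem~\ref{thm:main} is false for $k=2$, as $K_{D,D}$ shows. In Corollary~\ref{cor:tri} one cannot replace $o(\sqrt D)$ by $O(\sqrt D)$, because of a tripartite obstruction of the kind described in~\cite{Keevash}. Indeed, with $s=\lceil3\sqrt n\rceil$, every triangle packing of $K_{n,n,n-s}$ misses at least $3n^{3/2}$ edges, whereas $N/\sqrt{2D}\sim3n^{3/2}/\sqrt2$.

We obtain no rate of convergence. Theorem~\ref{thm:main} also does not contain all of~\cite{OpenAI,Keevash}, where convergence is in $L^2$ and, in~\cite{Keevash}, removal processes with polynomially large codegrees are covered. Our proofs are self-contained.

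\subsection{Methods}
Let $\lambda$ be the predicted degree at a given time, and let $y_v$ be the relative error in the degree $d_v$ of a vertex $v$. To first order $y$ has drift $-Ay$, where $A$ is the current adjacency matrix. In the maximum norm, this lets errors grow by a factor $s$ while $\lambda$ drops by a factor $s$, which is the barrier of~\cite{BB}. But $A+\operatorname{diag}(d_v)$ is positive semidefinite, so in mean square the factor should be only $s^{1/(k-1)}$. Random errors are created with size $\lambda^{-1/2}$. They should therefore be harmless for $k\ge4$, while $k=3$ is critical.

The difficulty is that a mean square bound does not justify linearization. We avoid linearizing by finding a convex function $f$ for which the drift of $\sum_vf(y_v)$ obeys the required bound edge by edge, however irregular the degrees are (\S\ref{sec:potential}). For $k=3$ the bound is exactly the critical one, and on its own it would lose a logarithm. To save it we subtract most of the noise from $y$ (\S\ref{sec:clean}). The subtracted part averages out over neighborhoods once $4$-cycles have become rare. Before that, a spectral argument shows that the noise hardly excites the fastest growing modes (\S\ref{sec:early}). These estimates are combined in \S\ref{sec:track}.

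When $\lambda$ has fallen to a large constant, we continue the process on the universal cover, where the same potential controls the survival probabilities. The tree recursion goes back to Spencer~\cite{Spencer}. The use of the cover, the linearized equation and its unstable tripartite mode all appear in~\cite{Keevash}. The differences of walk counts in \S\ref{sec:early} are relatives of the ladder variables of~\cite{BFL}.

\subsection{Comparison with semi-random constructions}
The constructions in~\cite{AKS,Spencer2,Vu} modify the greedy algorithm so that the degrees can be kept under control. In the linear case, \cite{AKS} gives a matching missing $O(ND^{-1/(k-1)})$ vertices for $k\ge4$, and $O(ND^{-1/2}\log^{3/2}D)$ vertices for $k=3$. For general codegrees, Vu~\cite{Vu} gives $O(N(\Delta/D)^{1/(k-1)}\log^{O(1)}D)$. Theorem~\ref{thm:codeg} shows that the unmodified algorithm achieves these bounds without the logarithmic factors. For $k\ge4$ and a wide range of parameters, still larger matchings can be found by augmentation~\cite{KKMO}.

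\section{The final number of vertices modulo degree estimates}\label{sec:reduction}

From now on $k\ge3$ is fixed, and $H$ runs through a sequence of $k$-uniform hypergraphs with codegrees at most $\Delta$ such that
\begin{equation}\label{eq:hyp}
L:=D/\Delta\to\infty,\qquad \max_v|\deg(v)/D-1|=o(L^{-1/2}).
\end{equation}
Unless we say otherwise, $\Delta$ may vary and edges may be repeated. Since $N\ge L$ for large $L$, the quantity $N_*:=NL^{-1/(k-1)}$ tends to infinity.

Give each edge \emph{weight} $1/\Delta$, so that the edges through two given vertices have total weight at most $1$. Give it also an independent exponential clock of rate $1/\Delta$. A vertex is \emph{alive} until it is covered, and an edge is alive while all of its vertices are. An edge is selected if it is alive when its clock rings. This generates the random greedy matching. The predicted proportion of alive vertices and their predicted weighted degree are
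\[
p(t)=\bigl(1+(k-1)D(1-e^{-t/\Delta})\bigr)^{-1/(k-1)},\qquad \lambda(t)=Lp^{k-1}e^{-t/\Delta}.
\]
They satisfy $p'=-\lambda p$ and $\lambda'=-(k-1)\lambda^2-\lambda/\Delta$. We work on a fixed interval $[0,T]$ with $T\ge1$. The letter $C$ denotes constants depending only on $k$ and $T$. Up to such constants,
\begin{equation}\label{eq:scales}
\lambda\asymp Lp^{k-1}\asymp(t+1/L)^{-1},\qquad Np\asymp N_*\lambda^{1/(k-1)}.
\end{equation}

Cycles and covering spaces of a hypergraph are those of its vertex--edge incidence graph. A cycle with $j$ edges is \emph{wide} if the union of these edges has at least $(j-1)(k-1)+2$ vertices. If there are no repeated edges, a shortest cycle is wide. Indeed, it covers at least $k+1$ vertices if $j=2$, and exactly $j(k-1)$ if $j\ge3$.

A \emph{chain} from $v$ is a sequence of distinct edges, the first containing $v$ and each meeting the next. The state of $v$ depends only on the edges in chains from $v$ with decreasing clocks. If the maximum degree is at most $\Lambda$, such a chain of length $R$ exists with probability at most
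\begin{equation}\label{eq:local}
(k\Lambda)^R/R!\,.
\end{equation}
In particular the process is well defined on infinite hypergraphs of bounded degree.

Let $t_1\in(0,1)$ be a small constant, and let $G$ be the hypergraph alive at time $t_1$. For $t\le t_1$ put
\[
x_v=\one_{\{v\text{ alive}\}},\qquad x_e=\Delta^{-1}\one_{\{e\text{ alive}\}}.
\]
For $t>t_1$, given $G$, run the process from time $t_1$ on the universal cover of each component of $G$. Replace the two indicators by the probabilities that a given lift of $v$ or $e$ is alive at time $t$, and put $x=0$ outside $G$. Sums over vertices and edges always range over those with $x>0$. At all times set
\[
\theta_{ve}=x_e/x_v\quad(v\in e),\qquad d_v=\sum_{e\ni v}\theta_{ve},\qquad X=\sum_vx_v.
\]
Sections~\ref{sec:potential}--\ref{sec:track} are devoted to the following estimate.

\begin{theorem}\label{thm:aux}
For all $T\ge1$ and $\epsilon>0$ there are $t_1\in(0,1)$ and $K$, depending only on $k,T,\epsilon$, such that the following hold for large $L$.
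\begin{enumerate}
\item[(i)] $\E\sum_{v\in V(G)}(1+d_v(t_1)^2)\le KN_*$.
\item[(ii)] $\E|X(T)-Np(T)|\le\epsilon Np(T)$.
\item[(iii)] If $\Delta$ and $\ell$ are fixed, there is a vertex set of expected size $o(N_*)$ that meets an edge of every wide cycle of $G$ with at most $\ell$ edges.
\end{enumerate}
\end{theorem}

To pass from the cover back to $G$ we use a lemma of Censor-Hillel, Haramaty and Karnin~\cite{CHK}. We include a version of their proof.

\begin{lemma}\label{lem:lip}
Let $a$ be an edge of a finite hypergraph $F$. Run the process on $F$ and on $F-a$ with the same clocks. The symmetric difference of the two matchings has expected size at most $1$.
\end{lemma}

\begin{proof}
Scan the edges in clock order and build sets $\cK$ and $\cS$. Discard an edge if it meets an earlier member of $\cK$. Otherwise put it in $\cS$ if it is $a$ or meets an earlier member of $\cS$, and in $\cK$ if not. By induction, the edges of $\cK$ lie in both matchings and the discarded edges lie in neither. So it suffices to bound $\E|\cS|$.

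Either $\cS$ is empty or it contains $a$. For a set $S\ni a$, induction along the scan shows that $\cS=S$ exactly when three independent events occur:
\begin{enumerate}
\item $a$ is the earliest edge of $S$;
\item each edge of $S\setminus\{a\}$ meets $a$ or an earlier edge of $S\setminus\{a\}$;
\item no edge of the greedy matching of $F-S$ meets an edge of $S$.
\end{enumerate}
The first has probability $1/|S|$. The other two together say that $\cS=S$ when the clock of $a$ is reset to $0$, and the probabilities of this sum to $1$ over $S$. Hence $\E|\cS|=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codeg}]
Otherwise there is a sequence of regular hypergraphs with $\E U/N_*\to\infty$. As $U\le N$, it has $L\to\infty$. But $U\le|V(G)|$, contradicting Theorem~\ref{thm:aux}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $T$ and $\epsilon$, and take $t_1$ from Theorem~\ref{thm:aux}. For a finite hypergraph $F$, let $\cU(F)$ be the number of vertices alive after running the process on $F$ for time $T-t_1$. Let $\widetilde\cU(F)$ be the sum, over $v\in V(F)$, of the probability that a lift of $v$ to the universal cover survives this long. Thus $\cU(G)$ is the number of vertices of $H$ alive at time $T$, and $\widetilde\cU(G)=X(T)$.

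By Lemma~\ref{lem:lip}, deleting an edge changes $\cU$ by at most $k$ in $L^1$. It also changes $\widetilde\cU$ by at most $k$. To see this, recall that a finite graph has finite covers of arbitrarily large girth. By~\eqref{eq:local}, $\widetilde\cU(F)$ is the limit of $\E\,\cU(F_n)/n$ along $n$-fold covers $F_n$ whose girth tends to infinity, and an edge of $F$ has $n$ lifts.

Obtain $G'$ from $G$ by deleting all edges at vertices of degree greater than a constant $\Lambda$. By (i), the expected number of deleted edges is $O(N_*/\Lambda)$. Fix $R$, and let the \emph{ball} of $v$ be the union of the chains from $v$ in $G'$ of length at most $R$. If the ball contains a cycle, it contains a wide one of bounded length. By (iii) and the degree bound, the expected number of such $v$ is $o(N_*)$. Every other ball is isomorphic to the corresponding ball in the cover.

Now replace each survival indicator by the one computed inside its ball. In $G'$ and in its cover, this changes the indicator with probability at most~\eqref{eq:local}. Given $G'$, each new indicator is independent of all but boundedly many others, so their sum has variance $O(|V(G)|)$. Altogether
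\[
\E|\cU(G)-X(T)|\le O(N_*/\Lambda)+2KN_*(k\Lambda)^R/R!+o(N_*).
\]
Letting $R\to\infty$ and then $\Lambda\to\infty$ shows that the left side is $o(N_*)$. Since $\epsilon$ is arbitrary, (ii) shows that the number of vertices alive at time $T$ differs from $Np(T)$ by $o(N_*)$ in $L^1$.

Finally, (i) with $T=\epsilon=1$ bounds the expected number of edges alive at time $1$ by $K'N_*$, where $K'$ depends only on $k$ and $\Delta$. Each of them is alive at time $T$ with probability at most $e^{-(T-1)/\Delta}$. So at most $kK'e^{-(T-1)/\Delta}N_*$ vertices are covered after time $T$ in expectation. Since $p(T)\sim((k-1)D(1-e^{-T/\Delta}))^{-1/(k-1)}$, the theorem follows on letting $T\to\infty$.
\end{proof}

\section{A potential for degree fluctuations}\label{sec:potential}

Put $\alpha=1$ if $k=3$, and $\alpha=12k/25$ if $k\ge4$. Then $\alpha\le k-2$, with equality only for $k=3$.

\begin{lemma}\label{lem:potential}
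There are functions $f\in C^2(\mathbb R)$ and $h$, with $f(0)=f'(0)=0$ and $2\le f''\le C$, such that $(1+r)h(r)\le\alpha f(r)$ and
\begin{equation}\label{eq:edge}
-\sum_{i=1}^kf(r_i)-\sum_{i\ne j}f'(r_i)\,r_j\le\sum_{i=1}^kh(r_i)
\end{equation}
for all $r,r_1,\dots,r_k>-1$. If $k=3$, both inequalities hold for all real arguments, and $0\le h\le7f$ on $[-2,\infty)$.
\end{lemma}

\begin{proof}
Let $a$ and $b$ be the sums of the positive and of the negative parts of the $r_i$, so that $\sum_ir_i=a-b$.

\smallskip\noindent\emph{The case $k\ge4$.}
Take $f(r)=r^2$ and $h(r)=\alpha r^2/(1+r)$, and let $\psi=f-h$. Then~\eqref{eq:edge} reads $\sum_i\psi(r_i)\le2(a-b)^2$. If $a\le\alpha-1$, no term on the left is positive. Otherwise the positive $r_i$ contribute at most $\psi(a)$. At most $n=k-1$ of the $r_i$ are negative, and $s\mapsto\psi(-s)$ is concave and decreasing on $[0,1)$, so they contribute at most $n\psi(-b/n)$.

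It remains to show that $\psi(a)+n\psi(-b/n)\le2(a-b)^2$. By monotonicity we may assume $b=\tau a$ with $0\le\tau\le1$. After division by $a^2$ the claim becomes
\[
1+\frac{\tau^2}n-2(1-\tau)^2\le\alpha\Bigl(\frac1{1+a}+\frac{\tau^2}{n-\tau a}\Bigr).
\]
Since $\tau(1+a)+(n-\tau a)\le k$, Cauchy--Schwarz shows that the right side is at least $\frac\alpha k(\sqrt\tau+\tau)^2\ge\frac{12}{25}\tau(1+3\tau)$. The left side is at most $-1+4\tau-\frac53\tau^2$. The difference of these bounds is $\frac{233}{75}\tau^2-\frac{88}{25}\tau+1$, which has negative discriminant.

\smallskip\noindent\emph{The case $k=3$.}
Let $g_\delta(r)$ be Huber's function~\cite{Huber}, equal to $r^2/2$ for $|r|\le\delta$ and to $\delta|r|-\delta^2/2$ otherwise. With $c=10^{-3}$, set
\[
g=\frac2{c^2}\int_0^cg_\delta\,d\delta,\qquad f(r)=r^2+g(r),\qquad
h(r)=\begin{cases}f(r)/(1+r),&r\ge0,\\ f(r)(1-r+r^2),&r<0.\end{cases}
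\]
Then $g''(r)=2c^{-2}(c-|r|)_+$ and $|r|-c/3\le g(r)\le\min\{|r|,r^2/c\}$. All claims other than~\eqref{eq:edge} are immediate. In terms of the linear functional $\cB(\varphi)=2\sum_i\varphi(r_i)+\sum_{i\ne j}\varphi'(r_i)r_j$, inequality~\eqref{eq:edge} reads
\begin{equation}\label{eq:edge3}
\sum_i(f-h)(r_i)\le\cB(f)=2(a-b)^2+\cB(g).
\end{equation}

Put $\beta=\min\{a,b\}$, $\sigma=\sum_ig_\delta'(r_i)$ and $u_i=r_i-g_\delta'(r_i)$. Expanding gives
\[
\cB(g_\delta)=\sigma^2+\sum_i(\delta|u_i|+\sigma u_i).
\]
There are only three variables, so $u_i>0$ forces $\sigma\ge-\delta$, and $u_i<0$ forces $\sigma\le\delta$. Hence every summand is nonnegative. If $\beta>2\delta$, at most two of the $r_i$ have each sign, so the positive parts and the negative parts of the $u_i$ each sum to at least $\beta-2\delta$. Thus $\cB(g_\delta)\ge2\delta(\beta-2\delta)_+$. Integrating,
\[
\cB(g)\ge\beta^3/(6c^2)\quad\text{if }\beta\le2c,\qquad \cB(g)\ge2\beta-8c/3\quad\text{if }\beta\ge2c.
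\]

On the left of~\eqref{eq:edge3}, the positive $r_i$ contribute at most $\min\{a^2,1001a^3\}$, and the negative ones contribute some $-E\le0$. If $\beta\le a/4$, then $a^2\le2(a-b)^2$ and we are done. If $a/4<\beta\le2c$, then $1001a^3\le64064\beta^3\le\cB(g)$ and we are done again. Suppose that $\beta>2c$. As $a^2\le2\beta^2+2(a-b)^2$, it suffices to show that
\[
2\beta-2\beta^2+E\ge8c/3.
\]
For $\beta\le1/3$ the left side is at least $4\beta/3\ge8c/3$. Otherwise let $s=\beta/2>1/6$. The function $u\mapsto f(u)(u+u^2)$ is convex and increasing for $u\ge0$, and $f(s)\ge s+s^2/2$. So $E\ge2f(s)(s+s^2)\ge2s^2+3s^3$, and the left side is at least $s(1+3(s-1)^2)>1/6$.
\end{proof}

\section{From degrees to clean vertices}\label{sec:clean}

Set $z_v=d_v/\lambda$, $y_v=z_v-1$ and $\Psi=\sum_vx_vy_v^2$. We will often use the identity
\begin{equation}\label{eq:count}
\sum_ex_e\sum_{v\in e}g_v=\lambda\sum_vx_vz_vg_v.
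\end{equation}
With $\omega(y)=\min\{y^2,|y|\}$, we also have
\begin{equation}\label{eq:omega}
|sy|\le s^2+\omega(y)\quad\text{for }|s|\le1,\qquad \sum_ex_e\sum_{u\in e}\omega(y_u)\le2\lambda\Psi.
\end{equation}

Write $\cD$ for the drift of a process. After $t_1$ this is the ordinary derivative. For a quantity $g_v$ attached to a vertex $v$, let $\dot g_v$ be its drift with the selections that cover $v$ left out, and let $\nabla_ag_v$ be its jump when an edge $a\not\ni v$ is selected. Put $[g]=\sum_ax_a\sum_{v\notin a}(\nabla_ag_v)^2$ before $t_1$, and $[g]=0$ afterwards. By Taylor's formula,
\begin{equation}\label{eq:ito}
\cD\sum_vx_v\varphi(g_v)\le-\sum_ex_e\sum_{v\in e}\varphi(g_v)+\sum_vx_v\varphi'(g_v)\dot g_v+\tfrac12\|\varphi''\|_\infty[g].
\end{equation}
After $t_1$ this uses $x_v'=-x_vd_v$.

\begin{lemma}\label{lem:drift}
On $[0,T]$ there are $0\le\Theta_{ve}\le C\sum_{u\in e}x_u$ such that
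\begin{equation}\label{eq:drift}
(\theta_{ve}/\lambda)^{\textstyle\cdot}=-\theta_{ve}\Bigl(\sum_{u\in e\setminus v}y_u-\Theta_{ve}/\lambda\Bigr).
\end{equation}
Summing over $e\ni v$ gives $\dot y_v$. Moreover, $[y]\le C(X+\Psi)$.
\end{lemma}

\begin{proof}
Before $t_1$, the rate at which $e$ dies and $v$ survives is $\sum_{u\in e\setminus v}d_u$ minus an overcount. Only edges that meet $e$ at least twice are overcounted, and their total weight is bounded. Together with the equation for $\lambda'$, this gives~\eqref{eq:drift}.

In a hypertree, a vertex $u$ is alive exactly when it is alive in each of the processes run separately on the branches at $u$. In that case these processes agree with the original one. So the branches are independent given that $u$ is alive, and after $t_1$ we have
\[
x_e'=-x_e\Bigl(\Delta^{-1}+\sum_{u\in e}(d_u-\theta_{ue})\Bigr).
\]
This gives~\eqref{eq:drift} with $\Theta_{ve}=\sum_{u\in e}\theta_{ue}\le k$. For distinct $u,v\in e$, the ratio $\theta_{ve}/x_u$ is at most $1$ at time $t_1$ and has logarithmic derivative at most $k$. Hence $\theta_{ve}\le Cx_u$, which gives the bound on $\Theta_{ve}$.

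Finally, let $I_{va}\le k$ be the weight of the alive edges that contain $v$ and meet $a$. Then $\nabla_ay_v=-I_{va}/\lambda$, and $\sum_ax_a\sum_{v\notin a}I_{va}\le k\sum_ud_u^2\le2k\lambda^2(X+\Psi)$.
\end{proof}

Next we split $y=m+r$, where $m$ will hold most of the noise when $k=3$. Let
\[
\eta(t)=\lambda(\min\{t,t_1\})^{-1/5}.
\]
This function is nondecreasing, is as small as we wish when $t_1$ is small, and satisfies $\int_0^T\eta\lambda\le C$. An alive vertex is permanently \emph{marked} at the first time $t\le t_1$ at which $\max\{|y_v|,|m_v|\}\ge\eta$. A vertex is \emph{clean} if it is alive and unmarked, and an edge is clean if all of its vertices are. Let $B(t)$ count the vertices marked by time $t$, including those that have since died.

If $k\ge4$, put $m\equiv0$ and $t_0=0$. If $k=3$, fix a small constant $p_0$ and define $t_0$ by $p(t_0)=p_0$. We choose $p_0$ before $t_1$, and write $C'$ for constants depending only on $k,T,p_0$. Note that $t_0\le C'/L$. Define $m$ as follows.
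\begin{itemize}
\item Before $t_0$ it is zero. At time $t_0$, set $m_v=y_v$ for each clean $v$.
\item On $(t_0,t_1]$, let $J_{va}\le I_{va}$ be the weight of the clean edges that contain $v$ and meet $a$. When $a\not\ni v$ is selected, $m_v$ drops by $J_{va}/\lambda$. Between selections it grows at rate $\sum_{a\not\ni v}x_aJ_{va}/\lambda$.
\item After $t_1$ it is constant.
\end{itemize}
Apart from the jump at $t_0$ we have $\dot m_v=0$ and $[m]\le[y]$. Since $m_v$ stops moving once $v$ is marked, $|m_v|\le2\eta$ at all times.

\begin{lemma}\label{lem:clean}
Let $t\le t_1$. A given set of $j$ vertices is clean at time $t$ with probability at most $C_jp^j$, where $C_j$ depends only on $j,k,T$. Moreover,
\[
\E B(t)\le CNL^{-3/5}+C\int_0^t\lambda^{2/5}\,\E(\lambda\Psi+X).
\]
\end{lemma}

\begin{proof}
While the set is clean, it is hit at rate at least $j\lambda(1-\eta)-\binom j2$. This proves the first claim.

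For the second, consider $\Xi=B+\eta^{-2}\sum_{v\text{ clean}}(y_v^2+m_v^2)$. By~\eqref{eq:hyp}, $\Xi(0)\le NL^{-3/5}$. Marking a vertex, dropping a dead vertex from the sum and increasing $\eta$ can only decrease $\Xi$, and at $t_0$ it at most doubles. By Lemma~\ref{lem:drift} and~\eqref{eq:omega}, the remaining drift is at most
\[
\eta^{-2}\Bigl(2\sum_{v\text{ clean}}|y_v\dot y_v|+2[y]\Bigr)\le C\eta^{-2}(\lambda\Psi+X).\qedhere
\]
\end{proof}

Now let $k=3$ and $t\le t_1$. For $u\ne v$, let $A(u,v)$ and $A_c(u,v)$ be the weights of the alive and of the clean edges containing $u$ and $v$. Both matrices have zero diagonal. A \emph{walk} is a sequence $v_0,e_1,v_1,\dots,e_j,v_j$ in which $v_{i-1}$ and $v_i$ are distinct vertices of $e_i$. Its weight is $\Delta^{-j}$. It is \emph{degenerate} if its edges cover fewer than $2j+1$ vertices, in which case one of its edges contains two vertices seen earlier. So if the weighted degrees are at most $b$, the degenerate walks of length $j$ from a given vertex have total weight $O_j(b^{j-1})$.

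\begin{lemma}\label{lem:four}
If $k=3$ and $t\le t_1$, then $\E\tr A_c^4\le C(NL^3p^8+\lambda^2\E X)$.
\end{lemma}

\begin{proof}
The trace is the weight of the clean closed walks of length $4$. All closed walks of length $4$ in $H$ have total weight at most $CNL^3$, and one that covers $8$ vertices is clean with probability at most $Cp^8$. In any other, some three cyclically consecutive steps form a degenerate walk, and the choices for the remaining edge have total weight at most $1$. Clean vertices have $d_v\le2\lambda$, so these walks contribute at most $C\lambda^2X$.
\end{proof}

\section{The early stage in the critical case}\label{sec:early}

In this section $k=3$ and $t\le t_0$, so $\lambda\sim Lp^2$. Vectors and matrices are indexed by the alive vertices, and $P=A/(2\lambda)$. Constants in $O(\cdot)$ may depend on $p_0$ and on the integers $j$ and $\ell$ below. The symmetric matrix $P$ has entries $O(1/L)$ and row sums at most $2p_0^{-2}$.

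\begin{lemma}\label{lem:early}
For $t\le t_0$ we have $\E\Psi\le C'N/L$. At time $t_0$, for large $L$,
\[
\E\|r\|_2^2=o(N/L),\qquad \E\|Pm\|_2^2\le\frac C{\log(1/p_0)}\cdot\frac N{Lp_0}.
\]
\end{lemma}

\begin{proof}
\emph{Moments.} Each $y_v$ is $O(1)$, has drift $-(Ay)_v+O(1)$, and makes jumps of size $O(1/L)$ at rate $O(L^2)$. Hence
\[
\cD\|y\|_4^4\le O\bigl(L\|y\|_4^4+\|y\|_2^2+N/L^2\bigr)\le O\bigl(L\|y\|_4^4+N/L\bigr).
\]
Since $t_0=O(1/L)$, Gronwall's inequality and then H\"older's give
\begin{equation}\label{eq:moments}
\E\|y\|_q^q=O(NL^{-q/2})\qquad(1\le q\le4).
\end{equation}
Lemma~\ref{lem:clean} now yields $\E B(t_0)=o(N)$. At time $t_0$ the vector $r$ is the restriction of $y$ to the marked vertices, so Cauchy--Schwarz gives $\E\|r\|_2^2=o(N/L)$. It therefore suffices to prove the last claim with $Py$ in place of $Pm$. Also $\tr A^4\le\tr A_c^4+O(L^3B)$, so Lemma~\ref{lem:four} gives, for large $L$,
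\begin{equation}\label{eq:trace}
\E\tr P^4\le CN/L.
\end{equation}

\emph{Walk counts.} We claim that for each fixed $j\ge0$,
\begin{equation}\label{eq:linear}
(P^jy)^{\textstyle\cdot}=-2\lambda P^{j+1}y+\beta,\qquad \nabla_a(P^jy)=-2P^{j+1}\one_a+\beta_a,
\end{equation}
where $\E\|\beta\|_2^2=O(N)$ and $\E\sum_ax_a\|\beta_a\|_2^2=o(N)$, uniformly in $t$. Here jumps at the vertices of $a$ are taken to be $0$.

Let $\Gamma_j=P^j\one$. Thus $\Gamma_j(v)$ is $(2\lambda)^{-j}$ times the weight of the alive walks of length $j$ from $v$, and $P^jy=\Gamma_{j+1}-\Gamma_j$. In particular $\|\Gamma_j-\one\|_q=O(\|y\|_q)$. Define $Q_j(v,u)$ like $\Gamma_j(v)$, but count each walk once for every $i$ with $u\in e_i\setminus v_{i-1}$. Then $Q_j\one=2j\Gamma_j$. Splitting a walk at its $i$th step gives
\[
Q_j=2\sum_{i=1}^jP^i+R_j,\qquad R_j=\sum_{i=1}^jP^{i-1}E_{j-i},
\]
where
\[
E_i(w,u)=\frac1{2\lambda}\sum_{e=\{w,u,u'\}}x_e\bigl(\Gamma_i(u)+\Gamma_i(u')-2\bigr).
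\]
The entries of $Q_j$ and $R_j$ are $O(1/L)$. Moreover $\sum_{v,u}|R_j(v,u)|=O(\|y\|_1)$, and Cauchy--Schwarz gives $\|R_jy\|_2^2=O(\|y\|_4^4)$.

Selecting $a$ destroys the walks that meet it. So $\nabla_a\Gamma_j(v)=-(Q_j\one_a)(v)+\epsilon_{va}$, where the overcount satisfies $0\le\epsilon_{va}=O(1/L)$. A nondegenerate walk is overcounted only by edges containing two of its vertices, and these have total weight $O(1)$. The degenerate walks have total weight $O(L^{j-1})$, and each meets edges of total weight $O(L)$. Hence $\sum_ax_a\epsilon_{va}=O(1)$. As $\sum_ax_a\one_a=\lambda(\one+y)$, we obtain coordinatewise
\[
\dot\Gamma_j=2j\lambda\Gamma_j-\lambda Q_j(\one+y)+O(1)=-\lambda Q_jy+O(1).
\]
Subtract the formulas for $j$ from those for $j+1$. The bound on $\beta$ follows from~\eqref{eq:moments}. The entries of $\beta_a$ are $O(1/L)$, and $\sum_ax_a\|\beta_a\|_1=O(N+L\|y\|_1)$. This gives the bound on $\beta_a$ and proves~\eqref{eq:linear}.

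\emph{The spectral estimate.} Put $s=2\log(p/p_0)$, so that $s'=-2\lambda$ and $s(t_0)=0$. Let
\[
\pi_s(\xi)=\xi\sum_{j=0}^\ell\frac{(-s\xi)^j}{j!},\qquad Z=\pi_s(P)y.
\]
Then $Z(t_0)=Py$. Given $\zeta>0$, fix $\ell$ so large that, for $|\xi|\le2p_0^{-2}$ and $0\le s\le2\log(1/p_0)$,
\[
|\pi_s(\xi)|\le2|\xi|e^{-s\xi},\qquad|\partial_s\pi_s(\xi)+\xi\pi_s(\xi)|\le\zeta.
\]
Apply~\eqref{eq:ito} to $\|Z\|_2^2$ and take expectations. By~\eqref{eq:moments}, the first term is $-\lambda\E\|Z\|_2^2+o(N)$. By~\eqref{eq:linear}, the second is at most $C'\zeta N+o(N)$. For the third, we use
\[
\sum_ax_a\one_a\one_a^{\mathsf T}=\lambda(\mathrm{Id}+2P+\operatorname{diag}y).
\]
The entries of $P^2\pi_s(P)^2$ are $O(1/L)$, so $\operatorname{diag}y$ contributes $O(\|y\|_1)$, and
\[
\E[Z]\le8\lambda\,\E\tr\bigl(P^2\pi_s(P)^2(\mathrm{Id}+2P)\bigr)+o(N).
\]
The factor $\mathrm{Id}+2P$ vanishes on the fastest growing mode. Precisely, on the spectrum of $P$,
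\[
\xi^2\pi_s(\xi)^2(1+2\xi)\le4\xi^4e^s(1+2\xi)_+e^{-s(1+2\xi)}\le4\xi^4(p/p_0)^2\min\{1/s,5p_0^{-2}\}.
\]
With~\eqref{eq:trace} we conclude that
\[
\bigl(p^{-1}\E\|Z\|_2^2\bigr)'\le\frac{CN}{Lp_0^2}\,\lambda p\min\{1/s,5p_0^{-2}\}+C'\zeta N+o(N).
\]
By~\eqref{eq:hyp}, $\|Z(0)\|_2^2=o(N/L)$. Since $\lambda p\,dt=-dp$, integration gives, at time $t_0$,
\[
\E\|Py\|_2^2\le\frac N{Lp_0}\Bigl(C\int_{p_0}^1\min\Bigl\{\frac1{2\log(p/p_0)},\frac5{p_0^2}\Bigr\}\,dp+C'\zeta+o(1)\Bigr).
\]
The integral is at most $C/\log(1/p_0)$, as one sees by splitting it at $2p_0$ and $\sqrt{p_0}$. Taking $\zeta$ small completes the proof.
\end{proof}

\section{Tracking the potential}\label{sec:track}

\subsection{Expected change}
We return to general $k$. Take $f$ from Lemma~\ref{lem:potential}, let $\chi(s)=s^2/(1+s^2)$, and define on $[t_0,T]$
\[
w_v=\frac1\lambda\sum_{e\ni v}\theta_{ve}\sum_{u\in e\setminus v}m_u,\qquad
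\Phi=\sum_vx_vf(r_v),\qquad W=\sum_vx_v\chi(w_v),\qquad Y=\sum_vx_v^2.
\]
For $k\ge4$ we have $r=y$ and $W=0$.

\begin{lemma}\label{lem:change}
On $(t_0,T]$,
\begin{equation}\label{eq:Phi}
\cD\Phi\le(\alpha+C\eta)\lambda\Phi+C\bigl(\lambda\sqrt{\Phi W}+\sqrt{\Phi Y}+\Phi+[r]\bigr).
\end{equation}
If $k=3$, then $[r]\le C(B+\Psi)$ before $t_1$, and
\begin{equation}\label{eq:W}
\cD W\le C\eta(\lambda\Psi+X)+C\bigl(B+\lambda^{-3}\tr A_c^4\bigr)\one_{\{t<t_1\}}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:drift},
\[
\dot r_v=-\sum_{e\ni v}\theta_{ve}\sum_{u\in e\setminus v}r_u-\lambda w_v+\frac1\lambda\sum_{e\ni v}\theta_{ve}\Theta_{ve}.
\]
Substitute this into~\eqref{eq:ito}. The first term here and the first term of~\eqref{eq:ito} combine, edge by edge, into the left side of~\eqref{eq:edge}. By~\eqref{eq:count} their total is at most
\[
\lambda\sum_{v:\,z_v>0}x_v(1+r_v+m_v)h(r_v)\le(\alpha+14\eta)\lambda\Phi.
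\]

For the other two terms, recall that $|f'(r)|\le C|r|$, $|w_v|\le4\eta z_v$ and $\Theta_{ve}\le C$. A vertex with $z_v>2$ has $z_v\le4r_v$, so all such vertices contribute at most $C(\eta\lambda+1)\Phi$. If $z_v\le2$ then $w_v^2\le2\chi(w_v)$, so for these vertices the $w$ term contributes at most $C\lambda\sqrt{\Phi W}$. By Cauchy--Schwarz and~\eqref{eq:count}, their $\Theta$ term contributes at most
\[
C\Bigl(\sum_{v:\,z_v\le2}x_vz_vr_v^2\Bigr)^{1/2}\Bigl(\sum_ux_u^3z_u\Bigr)^{1/2}\le C\sqrt{\Phi(Y+\Phi)}.
\]
This proves~\eqref{eq:Phi}.

Now let $k=3$. Before $t_1$, the alive edges that are not clean have total weight $\nu\le C\lambda(B+\Psi)$, because $z_v\le2+y_v^2$. Since $\nabla_ar_v=-(I_{va}-J_{va})/\lambda$,
\[
[r]\le\frac C{\lambda^2}\sum_{e\text{ not clean}}x_e\sum_{u\in e}d_u\le\frac C{\lambda^2}\Bigl(\lambda\nu+\sum_{u:\,z_u>2}d_u^2\Bigr)\le C(B+\Psi).
\]

To bound $\dot w_v$, consider one of its terms $(\theta_{ve}/\lambda)m_u$. The first factor has drift~\eqref{eq:drift}. The second has drift zero, but before $t_1$ we must leave out the selections that meet $e$, which changes its drift by at most $3\sum_{u'\in e}z_{u'}$. As $\lambda^{-1/2}\le\eta$ before $t_1$, we get at all times
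\[
|\dot w_v|\le C\eta\sum_{e\ni v}\theta_{ve}\Bigl(\sum_{u\in e}|y_u|+\lambda^{-1/2}\Bigr).
\]
Using $|\chi'|\le2\sqrt\chi\le2$ and~\eqref{eq:omega}, we deduce that
\[
\sum_vx_v\chi'(w_v)\dot w_v\le C\eta\sum_ex_e\sum_{v\in e}\chi(w_v)+C\eta(\lambda\Psi+X).
\]
For small $t_1$, the first term on the right is absorbed by the first term of~\eqref{eq:ito}.

It remains to bound $[w]$ before $t_1$. We have
\[
|\nabla_aw_v|\le4\eta I_{va}/\lambda+\lambda^{-2}\sum_{u\in a}(AA_c)(v,u).
\]
Only clean $u$ contribute, and they have $d_u\le2\lambda$. So $[w]\le C\eta^2[y]+C\lambda^{-3}\|AA_c\|_F^2$, where $\|\cdot\|_F$ is the Frobenius norm. The entries of $(A-A_c)A_c$ lie in $[0,4\lambda]$ and sum to at most $C\lambda\nu$. Hence
\[
\|AA_c\|_F^2\le2\tr A_c^4+C\lambda^3(B+\Psi),
\]
and~\eqref{eq:W} follows.
\end{proof}

\subsection{Concentration}

\begin{proof}[Proof of Theorem~\ref{thm:aux}]
Let $\kappa=(\alpha+1)/(k-1)$. Then $\kappa=1$ for $k=3$, and $\kappa<1$ otherwise. For a random quantity $F$ write
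\[
\widehat F=(Lp^{k-1})^\kappa\,\frac{\E F}{Np}.
\]
The factor multiplying $\E F$ is proportional to $p^\alpha$, so it cancels the term $\alpha\lambda\Phi$ in~\eqref{eq:Phi}.

Call a quantity \emph{negligible} if it is at most $\epsilon_0(p_0)+C'\epsilon_1(t_1)+o(1)$, where the functions $\epsilon_0,\epsilon_1$ depend only on $k,T$ and tend to $0$ at $0$. We can make such a quantity as small as we wish by choosing $p_0$, then $t_1$, then $L$. Put $q(t)=\min\{1,p(t)/p(t_1)\}$. By~\eqref{eq:scales} and dominated convergence,
\begin{equation}\label{eq:negl}
\int_0^T\lambda\sqrt\eta\quad\text{and}\quad\int_0^T\lambda^b\sqrt q\quad\text{are negligible, for each fixed }b<1.
\end{equation}

The process $X/p$ has drift $-(\lambda/p)\sum_vx_vy_v$. It makes jumps of size $k/p$ at rate at most $C\lambda(X+\Psi)$. Therefore
\begin{equation}\label{eq:X}
\E\Bigl|\frac{X(t)}{Np(t)}-1\Bigr|\le\int_0^t\frac{\lambda\sqrt{\E X\,\E\Psi}}{Np}+C\Bigl(\int_0^t\frac{\lambda\,\E(X+\Psi)}{(Np)^2}\Bigr)^{1/2}.
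\end{equation}
By Lemma~\ref{lem:early} and~\eqref{eq:hyp}, the right side is $o(1)$ for $t\le t_0$, and $\widehat\Phi(t_0)=o(1)$. Let $t_*\le T$ be maximal such that
\begin{equation}\label{eq:boot}
\widehat\Phi\le1\quad\text{and}\quad\E X\le2Np\qquad\text{on }[t_0,t_*].
\end{equation}
We work on this interval and improve both bounds.

\smallskip\noindent\emph{Step 1: degrees and marked vertices.}
Let $M=\sum_vx_vm_v^2$, which is zero unless $k=3$. Then $M\le X$ and $\Psi\le2\Phi+2M$. Before $t_1$ we have $(\E M)'\le\E[y]\le CNp$. By Lemma~\ref{lem:early} and~\eqref{eq:scales}, this gives $\E M\le C'Np/\lambda$. After $t_1$, $M$ is nonincreasing. Hence
\begin{equation}\label{eq:Psi}
\widehat\Psi\le2\widehat\Phi+C'q\le C'.
\end{equation}
The bound $\widehat\Psi\le C'$ holds on $[0,t_0]$ as well. Put $\gamma=\frac\alpha{k-1}-\frac25>0$. The integrand in Lemma~\ref{lem:clean} is at most $C'N_*\lambda^{1-\gamma}$, so
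\begin{equation}\label{eq:B}
\E B(t)\le C'N_*\lambda^{-\gamma}\qquad(t\le\min\{t_1,t_*\}).
\end{equation}
For $k=3$ the right side is at most $C'Np\lambda^{-3/5}$, and Lemma~\ref{lem:change} gives $\widehat{[r]}\le C'\lambda^{2/5}$. For $k\ge4$, Lemma~\ref{lem:drift} gives $\widehat{[r]}\le C\lambda^\kappa$. Since $[r]=0$ after $t_1$, in both cases $\int_{t_0}^{t_*}\widehat{[r]}$ is negligible.

\smallskip\noindent\emph{Step 2: the subtracted noise.}
Let $k=3$. By~\eqref{eq:W}, Lemma~\ref{lem:four} and Step~1,
\[
(\E W)'\le C'\eta Np+CN\lambda/L.
\]
At time $t_0$ we have $w=2Pm$, so Lemma~\ref{lem:early} bounds $\E W(t_0)$. Integrating, and using that $\eta$ is nondecreasing, we get
\[
\widehat W\le\frac C{\log(1/p_0)}\cdot\frac p{p_0}+Cp\log\frac{p_0}p+C'\eta.
\]
Since $\lambda\,dt=-dp/p$, it follows that
\[
\int_{t_0}^{t_*}\lambda\widehat W^{1/2}\le\frac C{\sqrt{\log(1/p_0)}}+C\sqrt{p_0}+C'\int_0^T\lambda\sqrt\eta,
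\]
which is negligible.

\smallskip\noindent\emph{Step 3: the potential.}
Let $\phi(t)=\max_{[t_0,t]}\widehat\Phi$ and $\upsilon=\E Y/(Np)$. Then $\upsilon\le2$, as $Y\le X$. Since $z_v<3/4$ forces $|r_v|>1/8$, after $t_1$ we have
\[
Y'=-2\lambda\sum_vx_v^2z_v\le-\tfrac32\lambda Y+C\lambda\Phi.
\]
Thus $\upsilon'\le-\frac12\lambda\upsilon+C\lambda\phi$ after $t_1$, and so $\upsilon\le2\sqrt q+C\phi$ throughout. Now take expectations in~\eqref{eq:Phi}. By Cauchy--Schwarz, \eqref{eq:boot} and $\lambda\ge1/C$,
\[
\widehat\Phi'\le C(\eta\lambda+\sqrt\lambda)\,\phi+C\bigl(\lambda\widehat W^{1/2}+\sqrt{\lambda q}+\widehat{[r]}\bigr).
\]
The coefficient of $\phi$ has integral at most $C$. The remaining terms have negligible integral, by Steps~1 and~2 and~\eqref{eq:negl}. By Gronwall's inequality, $\phi(t_*)$ is negligible.

\smallskip\noindent\emph{Step 4: conclusion.}
By~\eqref{eq:Psi}, for $t\le t_*$ the right side of~\eqref{eq:X} is at most
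\[
C\sqrt{\phi(t_*)}\int_0^T\lambda^{1-\kappa/2}+C'\int_0^T\lambda^{1-\kappa/2}\sqrt q+C'N_*^{-1/2}+o(1),
\]
which is negligible. Choose $p_0$ and $t_1$ so that, for large $L$, this quantity and $\phi(t_*)$ are both below $\min\{\epsilon,1/2\}$. Both inequalities in~\eqref{eq:boot} are then strict at $t_*$, so $t_*=T$ by continuity. This proves (ii). Part (i) follows from~\eqref{eq:boot} and~\eqref{eq:Psi} at time $t_1$, since $\lambda(t_1)\le C/t_1$.

For (iii), fix $s\in(0,t_1)$. As $\Delta$ is fixed, $H$ has $O(NL^{j-1})$ cycles with $j$ edges. By Lemma~\ref{lem:clean}, the expected number of wide ones whose edges are all clean at time $s$ is
\[
O\bigl(NL^{j-1}p(s)^{(j-1)(k-1)+2}\bigr)=O\bigl(Np(s)^2\bigr)=o(N_*).
\]
Take one vertex from each of these cycles, for $j\le\ell$, together with all vertices marked by time $s$. This set meets an edge of every wide cycle of $G$ with at most $\ell$ edges. By~\eqref{eq:B}, its expected size is at most $(C's^\gamma+o(1))N_*$. Since $s$ is arbitrary, a smallest such set has expected size $o(N_*)$.
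\end{proof}

\end{document}
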